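\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}

\title[The regular phases of the SLCE]
{The Regular Phases of the Special Lagrangian Curvature Equation}
\author{Claude}
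\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension $n\geq2$, the phases $\Theta$ for which the special Lagrangian curvature equation (SLCE) has interior regularity. If $|\Theta|=(n-2)\pi/2$ or $|\Theta|\geq(n-1)\pi/2$, every continuous viscosity solution is real analytic. For each of the other phases we construct a viscosity solution whose gradient jumps across a compact piece of a hyperplane, as well as smooth solutions which violate the interior $C^{1,\beta}$ estimate for any prescribed $\beta>0$.

Two further results limit this loss of regularity. Viscosity solutions are locally Lipschitz in every phase. In the supercritical range, smooth solutions obey a $C^{1,\alpha}$ estimate with an exponent that depends on the radius and on the gradient bound.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $u$ be a function on an open subset of $\R^n$, $n\geq2$, and let $\kappa_1,\ldots,\kappa_n$ be the principal curvatures of its graph for the upward normal. We study the special Lagrangian curvature equation (SLCE)
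\begin{equation}\label{eq:SLCE}
    \sum_{i=1}^n\arctan\kappa_i=\Theta,
    \qquad |\Theta|<\frac{n\pi}{2}.
\end{equation}
The equation is due to Smith \cite{Smi13}. With the eigenvalues of $D^2u$ in place of the $\kappa_i$, it becomes the special Lagrangian equation of Harvey--Lawson \cite{HL82}. The constant phase $\Theta$ is subcritical, critical or supercritical according as $|\Theta|$ is less than, equal to or greater than $(n-2)\pi/2$.

For the special Lagrangian equation, the critical phase separates regularity from singularity. Warren--Yuan \cite{WY10} and Wang--Yuan \cite{WY14} proved interior Hessian estimates at and above it. Below it there are the $C^{1,\alpha}$ singular solutions of Nadirashvili--Vl\u{a}du\c{t} \cite{NV10} and Wang--Yuan \cite{WY13}, and the non-$C^1$ solutions of Mooney--Savin \cite{MS24} and Mooney--Shankar \cite{MSh25}. Fan--Li--Wang \cite{FLW26} showed that even the gradient estimate fails there.

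For smooth solutions of the SLCE, Qiu--Zhou \cite{QZ24} obtained gradient estimates in all phases, and curvature estimates when the phase is critical or the graph is convex. Convexity is automatic if $\Theta\geq(n-1)\pi/2$. They conjectured that singular solutions exist in the supercritical case, and expected the curvature estimate to fail in the subcritical case. For $0<\Theta<\pi/2$, Qiu--Tao \cite{QT26} constructed Lipschitz viscosity solutions which are not $C^1$ in dimensions two and three. For the same phases in dimension two, Qiu--Tao \cite{QT26} and Wu \cite{Wu26} found smooth solutions with no uniform $C^{1,\beta}$ bound for $\beta>1/3$, and $C^{1,1/3}$ is put forward in \cite{QT26} as the threshold for nonconvex solutions. These examples extend to higher dimensions as cylinders, but their phase stays in $0<|\Theta|<\pi/2$. None of them is supercritical when $n\geq3$.

Our main result settles the question for all dimensions and all phases. Throughout, viscosity solutions are continuous by definition.

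\begin{theorem}\label{thm:main}
Let $n\geq2$ and $|\Theta|<n\pi/2$. The following are equivalent.
\begin{enumerate}
\item[(i)] $|\Theta|=(n-2)\pi/2$ or $|\Theta|\geq(n-1)\pi/2$.
\item[(ii)] Every viscosity solution of \eqref{eq:SLCE} is real analytic.
\item[(iii)] Every viscosity solution of \eqref{eq:SLCE} is $C^1$.
\item[(iv)] For all $R,L>0$, the smooth solutions in $B_R$ with $|Du|\leq L$ have uniformly bounded Hessians in $B_{R/2}$.
\item[(v)] There is $\beta\in(0,1]$ such that, for all $R,L>0$, the smooth solutions in $B_R$ with $|Du|\leq L$ have uniformly bounded seminorms $[Du]_{C^{0,\beta}(B_{R/2})}$.
\end{enumerate}
\end{theorem}

We call $\Theta$ \emph{regular} if (i) holds and \emph{singular} otherwise. The critical phase is thus an isolated regular phase. The implication (i)$\Rightarrow$(iv) is the estimate of Qiu--Zhou. To obtain (ii) from it, one needs smooth solutions which approximate a given viscosity solution. We produce them from a penalized obstacle problem, and so avoid boundary estimates for general Dirichlet data. The necessity of (i) follows from the next two theorems.

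The first concerns viscosity solutions. Its proof follows the scheme of Mooney--Savin \cite{MS24}, which was adapted to the three-dimensional SLCE in \cite{QT26}: a degenerate dual potential is continued across the boundary of a convex core by solving a Cauchy problem. Our core is a different one. It describes a curved edge lying in a vertical hyperplane, together with the normals turning around it. Turning the normal shrinks the curvatures of the edge. In every singular phase these curvatures can be chosen so that shrinking them \emph{increases} the sum of their arctangents. The same effect, for a single negative curvature, underlies the planar example in \cite{QT26}. We write $x=(y,z)\in\R^{n-1}\times\R$.

\begin{theorem}\label{thm:jump}
For every $n\geq2$ and every singular phase, there are a smooth bounded convex domain $\Omega\subset\R^n$, a compact convex set $\Gamma\subset\Omega\cap\{z=0\}$ of dimension $n-1$, and a viscosity solution
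\[
    u\in C^{0,1}(\Omega)\setminus C^1(\Omega)
\]
of \eqref{eq:SLCE}. The function $u$ is analytic in $\Omega\setminus\Gamma$, and $u_z$ jumps at every relative interior point of $\Gamma$.
\end{theorem}

The second concerns smooth solutions. As in \cite{NV10,WY13}, we use the Cauchy--Kovalevskaya theorem to make a dual potential degenerate. We prescribe the order of degeneration along one line, and the turning effect then forces nondegeneracy away from that line. It follows that $1/3$ is not a threshold for the equation, even in dimension two.

\begin{theorem}\label{thm:holder-failure}
Let $n\geq2$, let $\Theta$ be singular, let $m\geq1$ be an integer, and put $\alpha_m=1/(2m+1)$. There are $R>0$ and analytic solutions $u_\eps$ of \eqref{eq:SLCE} in $B_R$, $0<\eps\leq\eps_0$, such that
\[
    |Du_\eps|\leq1,\qquad
    \sup_\eps\|u_\eps\|_{C^{1,\alpha_m}(B_R)}<\infty,\qquad
    |(u_\eps)_{zz}(0)|=\frac1\eps,
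\]
and $[Du_\eps]_{C^{0,\beta}(B_{R/2})}\to\infty$ as $\eps\to0$ for every $\beta\in(\alpha_m,1]$. They converge uniformly to a viscosity solution $u_0$ which is analytic in $B_R\setminus\{0\}$ and satisfies
\[
    u_0(0,z)=c\,|z|^{1+\alpha_m},\qquad c\neq0.
\]
\end{theorem}

Our next result shows that Lipschitz continuity is the exact regularity of viscosity solutions in each singular phase. We prove it by the doubling method of Ishii--Lions \cite{IL90}. A related two-point argument was used by Li--Wei \cite{LW26} for the three-dimensional special Lagrangian equation, under a restriction on the height. No such restriction is needed for the SLCE.

\begin{theorem}\label{thm:lipschitz}
For every $n\geq2$ and every phase, a viscosity solution $u$ of \eqref{eq:SLCE} in $\Omega$ is locally Lipschitz. If $\Omega'\Subset\Omega''\Subset\Omega$, its Lipschitz constant on $\Omega'$ is bounded in terms of $n$, $\Omega'$, $\Omega''$ and a modulus of continuity of $u$ on $\Omega''$.
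\end{theorem}

Finally, the SLCE is not invariant under dilations, so the order of the quantifiers in (v) matters. Above the critical phase, a H\"older estimate survives if the exponent may depend on the data.

\begin{theorem}\label{thm:holder}
Let $n\geq2$ and $(n-2)\pi/2<|\Theta|<(n-1)\pi/2$. For all $R,L>0$ there are $\alpha,C>0$, depending only on $n,\Theta,R,L$, such that every smooth solution of \eqref{eq:SLCE} in $B_R$ with $|Du|\leq L$ satisfies
\[
    [Du]_{C^{0,\alpha}(B_{R/2})}\leq C.
\]
\end{theorem}

This range contains all singular phases when $n=2$. In this range the radius in Theorem~\ref{thm:holder-failure} must tend to zero as $m\to\infty$. Also, by Theorems~\ref{thm:lipschitz} and~\ref{thm:holder}, the solution in Theorem~\ref{thm:jump} is not a uniform limit of smooth solutions near any of its jump points. We do not know whether Theorem~\ref{thm:holder} holds in subcritical phases.

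\section{Preliminaries}\label{sec:prelim}

We fix notation, compute the change of phase under a rank-one perturbation, and derive the dual equation on which both counterexamples rest.

\subsection{The graphical equation and viscosity solutions}

Put $W=\sqrt{1+|Du|^2}$. The graph $M$ of $u$ has upward normal $\nu=(-Du,1)/W$, second fundamental form $h=D^2u/W$ and mean curvature $H=\sum\kappa_i$. As in \cite{QT26}, let
\[
    P(p):=\sqrt{1+|p|^2}\,(I+p\otimes p),\qquad
    S[u]:=P(Du)^{-1/2}D^2u\,P(Du)^{-1/2}.
\]
The eigenvalues of $S[u]$ are the $\kappa_i$. With
\[
    \cA(S):=\tr\arctan S,\qquad
    F(p,X):=\cA\bigl(P(p)^{-1/2}XP(p)^{-1/2}\bigr),
\]
equation \eqref{eq:SLCE} reads $F(Du,D^2u)=\Theta$. Since $D\cA(S)=(I+S^2)^{-1}$, the analytic function $F$ is uniformly elliptic on bounded sets. Replacing $u$ by $-u$ changes the sign of the phase.

\begin{definition}
A continuous function $u$ is a viscosity subsolution if $F(D\varphi,D^2\varphi)\geq\Theta$ at each point where a $C^2$ function $\varphi$ touches $u$ locally from above. It is a viscosity supersolution if the reverse inequality holds at each point where $\varphi$ touches $u$ locally from below. It is a viscosity solution if it has both properties.
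\end{definition}

Both properties pass to locally uniform limits. We need comparison only when one of the two functions is smooth.

\begin{lemma}\label{lem:comparison}
Let $U$ be bounded and open, let $u\in C(\overline U)$ be a viscosity supersolution, and let $v\in C^2(\overline U)$ satisfy $F(Dv,D^2v)\geq\Theta$. Then $\max_{\overline U}(v-u)=\max_{\partial U}(v-u)$. The same holds for $u-v$ if $u$ is a subsolution and $F(Dv,D^2v)\leq\Theta$.
\end{lemma}

\begin{proof}
The linearization of $F$ at $v$ is uniformly elliptic with bounded coefficients. Hence $v+\eta e^{\lambda x_1}$ is a strict subsolution for $\lambda$ large and all sufficiently small $\eta>0$, and $v+\eta e^{\lambda x_1}-u$ has no interior maximum. Let $\eta\to0$. The other case is symmetric.
\end{proof}

For $\Theta\geq(n-2)\pi/2$, the set
\[
    \cC_\Theta:=\{S:\cA(S)\geq\Theta\}
\]
is convex \cite[Lemma~2.1]{Yu06}. By \cite[Lemma~2.1]{WY14}, the eigenvalues $\kappa_1\geq\dots\geq\kappa_n$ of any $S\in\cC_\Theta$ and their elementary symmetric functions satisfy
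\begin{equation}\label{eq:cone-facts}
    \kappa_{n-1}\geq|\kappa_n|,\qquad
    \sigma_k(\kappa)\geq0\quad(1\leq k\leq n-1).
\end{equation}

\subsection{Rank-one perturbations}

Below, $\arg$ takes values in $(-\pi,\pi)$.

\begin{lemma}\label{lem:rank-one}
Let $N$ be symmetric, $\xi\in\R^n\setminus\{0\}$, and $\zeta:=\xi^T(P(p)+\ii N)^{-1}\xi$. Then $\re\zeta>0$, and for every $c\in\R$,
\[
    F(p,N+c\,\xi\otimes\xi)=F(p,N)+\arg(1+\ii c\zeta).
\]
\end{lemma}

\begin{proof}
After congruence by $P(p)^{-1/2}$ we may assume $p=0$. Then $\re\zeta=\xi^T(I+N^2)^{-1}\xi>0$. The number $\cA(N)$ is an argument of $\det(I+\ii N)$, and
\[
    \det(I+\ii N+\ii c\,\xi\otimes\xi)=(1+\ii c\zeta)\det(I+\ii N).
\]
So the identity holds modulo $2\pi$. Both sides are continuous in $c$, because $1+\ii c\zeta$ is not real for $c\neq0$, and they agree at $c=0$.
\end{proof}

\subsection{Partial Legendre duality}

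For a $C^2$ function $w(y,t)$ of $(y,t)\in\R^{n-1}\times\R$, set
\[
    p:=(-D_yw,t),\qquad \xi:=(-D_yw_t,1),\qquad
    N:=\begin{pmatrix}-D_y^2w&0\\0&0\end{pmatrix}.
\]
With $\zeta$ as in Lemma~\ref{lem:rank-one}, define
\[
    \cF[w]:=F(p,N)+\arg(w_{tt}+\ii\zeta).
\]
Since $\re\zeta>0$, this is an analytic function of $(t,Dw,D^2w)$, also where $w_{tt}=0$, and it is strictly decreasing in $w_{tt}$. The operator $\cF$ commutes with the reflection of any one of the variables $y_1,\ldots,y_{n-1},t$. At a point where $D_yw=D_yw_t=0$ and $D_y^2w$ is diagonal, we have $\zeta=(1+t^2)^{-3/2}$, and so
\begin{equation}\label{eq:axis}
    \cF[w]=\sum_{i=1}^{n-1}\arctan\frac{-w_{ii}}{\sqrt{1+t^2}}
    +\frac\pi2-\arctan\bigl((1+t^2)^{3/2}w_{tt}\bigr).
\end{equation}

Suppose that $w_{tt}\geq0$ on a convex domain. On the image of the map $T_w(y,t):=(y,w_t)$, define the partial Legendre transform
\[
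    w^*(y,z):=\max_t\,\bigl(tz-w(y,t)\bigr).
\]

\begin{lemma}\label{lem:legendre}
If $w_{tt}(y,t)>0$, then $u=w^*$ is $C^2$ near $T_w(y,t)$, and it is analytic there if $w$ is analytic near $(y,t)$. At corresponding points,
\[
    Du=p,\qquad D^2u=N+\frac{\xi\otimes\xi}{w_{tt}},\qquad
    F(Du,D^2u)=\cF[w].
\]
\end{lemma}

\begin{proof}
The map $T_w$ is a local diffeomorphism, and $u=tz-w$ with $z=w_t$. This gives $Du=p$. Moreover $dt=\xi\cdot dx/w_{tt}$ and $dp=N\,dx+\xi\,dt$. The last identity is Lemma~\ref{lem:rank-one} with $c=1/w_{tt}$.
\end{proof}

\subsection{The curvatures of the edge}

The counterexamples use the hypothesis on the phase only through the following lemma.

\begin{lemma}\label{lem:edge}
Let $\Theta$ be singular. After changing its sign if necessary, there are real numbers $a_1,\ldots,a_{n-1}$ with
\[
    \sum_{i=1}^{n-1}\arctan a_i=\Theta-\frac\pi2,\qquad
    \gamma:=-\sum_{i=1}^{n-1}\frac{a_i}{1+a_i^2}>0.
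\]
\end{lemma}

\begin{proof}
In the subcritical case, assume $-(n-2)\pi/2<\Theta\leq0$. Then $(\Theta-\pi/2)/(n-1)$ lies in $(-\pi/2,0)$, and we let every $a_i$ be its tangent. In the supercritical case, assume $\Theta=(n-1)\pi/2-\theta$ with $0<\theta<\pi/2$, and put
\[
    a_1=\dots=a_{n-2}=\cot s,\qquad a_{n-1}=\tan\bigl((n-2)s-\theta\bigr).
\]
The first identity holds for small $s>0$, and $\gamma\to\sin\theta\cos\theta>0$ as $s\to0$.
\end{proof}

In Sections~\ref{sec:jump} and~\ref{sec:holder-failure} we fix this sign and these numbers. The turning effect described in the introduction is the expansion
\begin{equation}\label{eq:turning}
    \sum_{i=1}^{n-1}\arctan\frac{a_i}{\sqrt{1+t^2}}+\frac\pi2
    =\Theta+\frac\gamma2t^2+O(t^4).
\end{equation}
We call $t=0$, $Dw=0$, $D^2w=-\diag(a_1,\ldots,a_{n-1},0)$ the \emph{base jet}. There $\cF=\Theta$. When $p=0$ one has $\zeta=1+O(|D_yw_t|^2)$. Therefore the derivative of $\cF$ with respect to $D^2w$ at the base jet is
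\begin{equation}\label{eq:dual-elliptic}
    (\cF^{jk})=-\diag\Bigl(\frac1{1+a_1^2},\ldots,\frac1{1+a_{n-1}^2},1\Bigr)<0.
\end{equation}
In particular, near the base jet every hypersurface is noncharacteristic.

\section{A viscosity solution with a gradient jump}\label{sec:jump}

To prove Theorem~\ref{thm:jump}, we start from a potential which does not depend on $t$ and whose dual phase has a nondegenerate minimum just below $\Theta$. We keep it where the dual phase is at most $\Theta$, and continue it by a solution of $\cF=\Theta$.

\begin{lemma}\label{lem:core}
There are a bounded convex open set $U\subset\R^n$, a compact strictly convex body $K\subset U$ symmetric under $t\mapsto-t$, and $w\in C^2(\overline U)$, such that
\begin{enumerate}
\item[(a)] $w_t=0$ and $\cF[w]\leq\Theta$ on $K$;
\item[(b)] $w$ is analytic, $w_{tt}>0$ and $\cF[w]=\Theta$ in $U\setminus K$.
\end{enumerate}
\end{lemma}

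\begin{proof}
For $B>0$ and $\eta\geq0$, let
\[
    \Phi(y,t):=-\frac12\sum_i(a_i-\eta)y_i^2-B\sum_iy_i^4,\qquad
    \rho:=\cF[\Phi]-\Theta.
\]
The analytic function $\rho$ is even in each variable, so $D\rho(0)=0$ and $D^2\rho(0)$ is diagonal. For $\eta=0$, formulas \eqref{eq:axis}--\eqref{eq:dual-elliptic} give
\[
    \rho(0)=0,\qquad \rho_{tt}(0)=\gamma,\qquad
    \rho_{ii}(0)=\frac{24B}{1+a_i^2}+c_i,
\]
where $c_i$ does not depend on $B$. Fix $B$ so that $D^2\rho(0)>0$. For small $\eta>0$ we have $\rho(0)<0$, and $D^2\rho\geq cI>0$ on a ball centered at $0$, with the ball and $c$ independent of $\eta$. We work in this ball. The set $K:=\{\rho\leq0\}$ is a strictly convex body with $D\rho\neq0$ on $\partial K$, and it shrinks to the origin as $\eta\to0$. Fix $\eta$ so small that $(\cF^{jk})<0$ at the jets of $\Phi$ on $K$.

Along $\partial K$ we have $\cF[\Phi]=\Theta$, and the equation can be solved for the second normal derivative. By the Cauchy--Kovalevskaya theorem, near each point of $\partial K$ there is a unique analytic solution of $\cF[v]=\Theta$ having the same $2$-jet as $\Phi$ along $\partial K$. By uniqueness, these define one solution $v$ in a neighborhood of $\partial K$. Write
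\[
    v=\Phi+\mu\rho^3
\]
with $\mu$ analytic. Then
\[
    0=\cF[v]-\Theta=\rho+6\mu\rho\,\cF^{jk}\rho_j\rho_k+O(\rho^2),
\]
so $\mu=-(6\cF^{jk}\rho_j\rho_k)^{-1}>0$ on $\partial K$. Since $\Phi_t=0$, we have for $\rho>0$
\[
    \frac{v_{tt}}{\rho}
    =6\mu\rho_t^2+6\mu_t\rho\rho_t+3\mu\rho\rho_{tt}+\mu_{tt}\rho^2
    \geq3\mu\rho\rho_{tt}-C\rho^2.
\]
As $\rho_{tt}\geq c$, this is positive on $\{0<\rho\leq\rho_0\}$ for some small $\rho_0>0$. Take $U:=\{\rho<\rho_0\}$, and let $w=\Phi$ on $K$ and $w=v$ outside $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
On each segment of $U$ parallel to the $t$-axis, $w_t$ vanishes on the part in $K$ and is strictly increasing elsewhere. Each value of $w_t$ on such a segment therefore lies strictly between two other values. By continuity and the intermediate value theorem, $T_w(U)$ is open. It contains
\[
    \Gamma:=T_w(K)=\{(y,0):(y,0)\in K\}.
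\]
Choose a smooth convex domain $\Omega$ with $\Gamma\subset\Omega\Subset T_w(U)$, and let $u:=w^*$. By Lemma~\ref{lem:legendre}, $u$ is an analytic solution in $\Omega\setminus\Gamma$. If $(y,0)$ is a relative interior point of $\Gamma$, the segment of $K$ over $y$ is $[-t_+,t_+]$ with $t_+>0$, and
\[
    u_z(y,0^\pm)=\pm t_+.
\]

Let $w_\eps:=w+\eps t^2/2$. Then $(w_\eps)_{tt}>0$. Since $p$, $\xi$ and $N$ are unchanged, $\cF[w_\eps]<\cF[w]\leq\Theta$. The intermediate value argument above shows that $\Omega\subset T_{w_\eps}(U)$ for small $\eps>0$. So the functions $w_\eps^*$ are $C^2$ supersolutions in $\Omega$, their gradients are uniformly bounded, and $|w_\eps^*-u|\leq C\eps$. Hence $u$ is a Lipschitz viscosity supersolution.

Finally, suppose that $\varphi\in C^2$ touches $u$ from above at $(y_0,0)\in\Gamma$. Then
\[
    (z,t)\longmapsto\varphi(y_0,z)-tz+w(y_0,t)
\]
is nonnegative near $(0,0)$ and vanishes there. But its Hessian at that point has determinant $-1$, because $w_{tt}(y_0,0)=0$. So no such $\varphi$ exists, and $u$ is also a subsolution.
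\end{proof}

\section{Failure of interior H\"older estimates for the gradient}\label{sec:holder-failure}

For Theorem~\ref{thm:holder-failure} we pose the Cauchy problem on a hyperplane containing the $t$-axis. The profile along the axis is then part of the data.

\begin{proof}[Proof of Theorem~\ref{thm:holder-failure}]
Write $y=(y_1,y')$, where $y'$ is absent if $n=2$, and put $\delta:=\gamma/(4n+4)$. Consider $\cF[w]=\Theta$ with the following data on $\{y_1=0\}$:
\[
    w=-\frac12\sum_{i=2}^{n-1}a_iy_i^2+\frac\eps2t^2
      +\frac{\delta\,t^{2m+2}}{2m+2}+\frac\delta2t^2|y'|^2,
    \qquad w_{y_1}=0.
\]
For $\eps=0$, these data and the value $w_{11}=-a_1$ give the base jet at the origin. By \eqref{eq:dual-elliptic}, the equation can be solved for $w_{11}$ near that jet. We apply the Cauchy--Kovalevskaya theorem with $\eps$ as an extra variable. This gives a solution $w^\eps(y,t)$, analytic in $(y,t,\eps)$ near $0$, with $w^0_{11}(0)=-a_1$. In view of the data,
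\begin{equation}\label{eq:wtt}
    w^\eps_{tt}=\eps+(2m+1)\delta t^{2m}+\delta|y'|^2+y_1^2\,b(y,t,\eps)
\end{equation}
for an analytic function $b$.

We claim that $b(0)>0$. On the axis $y=0$, the data show that \eqref{eq:axis} applies. For $\eps=0$ it gives
\[
    \arctan\frac{-w^0_{11}(0,t)}{\sqrt{1+t^2}}
    +\sum_{i=2}^{n-1}\arctan\frac{a_i-\delta t^2}{\sqrt{1+t^2}}
    +\frac\pi2-\arctan\bigl((2m+1)\delta t^{2m}(1+t^2)^{3/2}\bigr)=\Theta.
\]
So $w^0_{11}(0,t)$ is even in $t$, and by \eqref{eq:wtt} it equals $-a_1+b(0)t^2+O(t^4)$. We compare coefficients of $t^2$, using \eqref{eq:turning}. The last arctangent contributes $3\delta$ if $m=1$ and nothing otherwise. Thus
\[
    \frac{b(0)}{1+a_1^2}\geq\frac\gamma2-(n-2)\delta-3\delta=\frac\gamma4>0.
\]

Consequently there are $r,\eps_0,c>0$ such that
\begin{equation}\label{eq:wtt-lower}
    w^\eps_{tt}\geq\eps+c\,(t^{2m}+|y|^2),\qquad |D_yw^\eps|^2+t^2\leq1
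\end{equation}
for $|y|,|t|\leq r$ and $0\leq\eps\leq\eps_0$. Since $\pm w^\eps_t(y,\pm r)\geq\delta r^{2m+1}-C|y|$, the image of the open cylinder under $T_{w^\eps}$ contains a ball $\overline B_R$ independent of $\eps$. Put $u_\eps:=(w^\eps)^*$ there. By Lemma~\ref{lem:legendre}, $u_\eps$ is an analytic solution with $|Du_\eps|\leq1$ if $\eps>0$, and $u_0$ is analytic away from the origin. The definition of the transform shows that $u_\eps\to u_0$ uniformly, so $u_0$ is a viscosity solution.

Let $(y,z)$ and $(\tilde y,\tilde z)$ correspond to $(y,t)$ and $(\tilde y,\tilde t)$. Integrating \eqref{eq:wtt-lower} gives
\[
    c'|t-\tilde t|^{2m+1}\leq|w^\eps_t(y,t)-w^\eps_t(y,\tilde t)|
    \leq|z-\tilde z|+C|y-\tilde y|.
\]
As $Du_\eps=(-D_yw^\eps,t)$ is uniformly Lipschitz in $(y,t)$, the $C^{1,\alpha_m}$ bound follows.

On the axis we have exactly
\[
    z=\eps t+\delta t^{2m+1},\qquad (u_\eps)_z(0,z)=t.
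\]
Hence $(u_\eps)_{zz}(0)=1/\eps$. For $t=\eps^{1/(2m)}$ we get $z=(1+\delta)t^{2m+1}$, and $t/z^\beta\to\infty$ whenever $\beta>\alpha_m$. For $\eps=0$ we get
\[
    u_0(0,z)=\frac{\delta^{-\alpha_m}}{1+\alpha_m}|z|^{1+\alpha_m}.\qedhere
\]
\end{proof}

\section{Lipschitz regularity in every phase}\label{sec:lipschitz}

The proof of Theorem~\ref{thm:lipschitz} rests on the next lemma. It converts concavity of the test function in one direction into a gap between two phases, however large the matrices are.

\begin{lemma}\label{lem:gap}
Let $X,Y$ be symmetric, $|e|=1$ and $g>0$. If
\[
    \xi^TX\xi\leq(\xi+\tau e)^TY(\xi+\tau e)-g\tau^2
    \qquad\text{for all }\xi\in\R^n,\ \tau\in\R,
\]
then $\cA(X)\leq\cA(Y)-2\arctan(2g)$.
\end{lemma}

\begin{proof}
Taking $\xi=0$ gives $e^TYe\geq g$. By decreasing $g$ and passing to the limit, we may assume $\mu:=e^TYe-g>0$. Minimizing over $\tau$ gives $X\leq Y-\mu^{-1}Ye\otimes Ye$. By Lemma~\ref{lem:rank-one}, $\cA(X)-\cA(Y)\leq\arg Z$, where
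\[
    Z:=\mu-\ii\,e^TY^2(I+\ii Y)^{-1}e=e^TY(I+\ii Y)^{-1}e-g
\]
has negative imaginary part. For real $\lambda$, the number $\lambda/(1+\ii\lambda)$ lies on the circle with center $-\ii/2$ and radius $1/2$. Diagonalizing $Y$, we see that $Z$ lies in the closed disc with center $-g-\ii/2$ and radius $1/2$. This disc is tangent to the negative real axis and subtends the angle $2\arctan\frac1{2g}$ at the origin. Therefore $\arg Z\leq-\pi+2\arctan\frac1{2g}=-2\arctan(2g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lipschitz}]
It suffices to work in a ball $\overline B_{4r}\subset\Omega''$ with $r\leq1/18$. Set
\[
    \omega_1(s)=s^{1/2},\qquad\omega_2(s)=s^{3/4},\qquad\omega_3(s)=s-s^{3/2}.
\]
On $(0,2r]$ these satisfy $\omega_j'\geq1/2$ and $0<-s\omega_j''\leq\omega_j'$. We show successively for $j=1,2,3$ that, if $L_j$ is large enough,
\begin{equation}\label{eq:modulus}
    u(x_0)-u(x')\leq L_j\,\omega_j(|x_0-x'|)
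    \qquad\text{for }|x_0|\leq(4-j)r,\ |x'-x_0|\leq r.
\end{equation}
The case $j=3$ proves the theorem. All constants and rates of convergence below depend only on $n$, $r$ and the modulus of continuity of $u$.

Suppose that \eqref{eq:modulus} fails at $x_0$ with $L_j=L$. Let $\varphi:=L\omega_j$ and $\chi(x):=C_0|x-x_0|^4$, where $C_0(r/2)^4>\osc_{B_{4r}}u$. The function
\[
    u(x)-u(x')-\varphi(|x-x'|)-\chi(x)
\]
has a positive maximum on $\overline B_r(x_0)\times\overline B_r(x_0)$, at a point $(\bar x,\bar x')$. Put
\[
    s:=|\bar x-\bar x'|>0,\qquad e:=\frac{\bar x-\bar x'}s,\qquad
    d:=u(\bar x)-u(\bar x'),\qquad a:=\varphi'(s)\geq\frac L2.
\]
Then $d>\varphi(s)+\chi(\bar x)\geq as+\chi(\bar x)$. It follows that $|\bar x-x_0|<r/2$, and that $s\to0$ and $d\to0$ as $L\to\infty$. So the maximum is interior for large $L$. The vectors $q:=ae$ and $p:=q+D\chi(\bar x)$ satisfy $|p-q|\leq Cd^{3/4}$.

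We apply the theorem on sums \cite[Theorem~3.2]{CIL92}, with its parameter so small that the error matrix is at most the identity. It gives symmetric $X,Y$ with $F(p,X)\geq\Theta\geq F(q,Y)$ and
\begin{equation}\label{eq:sums}
    v^TXv-v'^TYv'\leq\varphi''(s)\bigl((v-v')\cdot e\bigr)^2
    +\frac as\bigl|(v-v')^\perp\bigr|^2+C\bigl(|v|^2+|v'|^2\bigr)
\end{equation}
for all $v,v'\in\R^n$. Here $\perp$ denotes the component orthogonal to $e$.

With $\langle p\rangle:=\sqrt{1+|p|^2}$, the matrix
\[
    E(p):=P(p)^{-1/2}
    =\langle p\rangle^{-1/2}\Bigl(I-\frac{p\otimes p}{\langle p\rangle(\langle p\rangle+1)}\Bigr)
\]
satisfies $|E(p)|\leq\langle p\rangle^{-1/2}$ and $|DE(p)|\leq C\langle p\rangle^{-3/2}$. In \eqref{eq:sums}, take $v=E(p)\xi$ and $v'=E(q)(\xi+\tau e)$. Then
\[
    v-v'=v_0-\tau\langle q\rangle^{-3/2}e,\qquad
    |v_0|\leq Ca^{-3/2}d^{3/4}|\xi|,
\]
and $((v-v')\cdot e)^2\geq\frac12\tau^2\langle q\rangle^{-3}-|v_0|^2$. Since $-a/s\leq\varphi''(s)<0$, the matrices $E(p)XE(p)-\ell I$ and $E(q)YE(q)+\ell I$ satisfy the hypothesis of Lemma~\ref{lem:gap}, with
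\[
    g:=\frac{|\varphi''(s)|}{2\langle q\rangle^3},\qquad
    \ell:=C\Bigl(\frac1a+\frac{d^{3/2}}{sa^2}\Bigr).
\]
Adding $\pm\ell I$ changes $\cA$ by at most $n\ell$. Hence
\begin{equation}\label{eq:gain-loss}
    \arctan(2g)\leq n\ell.
\end{equation}
On the other hand, $as\leq d$ gives
\[
    \frac\ell g\leq\frac{Ca}{s|\varphi''(s)|}\bigl(as+d^{3/2}\bigr)
    \leq\frac{C\omega_j'(s)}{s|\omega_j''(s)|}\,d.
\]
We examine the three steps.
\begin{itemize}
\item If $j=1$, then $sa^2=L^2/4$ and $\ell/g\leq Cd$.
\item If $j=2$, the first step gives $d^{3/2}\leq Cs^{3/4}$. Also $sa^2\geq cL^2s^{1/2}$ and $\ell/g\leq Cd$.
\item If $j=3$, the second step gives $d^{3/2}\leq Cs^{9/8}$. Also $sa^2\geq cL^2s$ and $\ell/g\leq Cs^{-1/2}d\leq Cs^{1/4}$.
\end{itemize}
In each case $\ell\to0$ and $\ell/g\to0$ as $L\to\infty$. This contradicts \eqref{eq:gain-loss} for large $L$.
\end{proof}

\section{Analyticity in the regular phases}\label{sec:regular}

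This section completes the proof of Theorem~\ref{thm:main}. In both subsections $\Theta$ is a positive regular phase. Thus $n\geq3$ if $\Theta$ is critical, and smooth solutions are locally convex otherwise.

\subsection{The curvature estimate of Qiu--Zhou}

The estimate in \cite{QZ24} is stated on a ball of fixed radius, and we need it on small balls. We therefore recall how it follows from their Jacobi inequality, by the integral method of \cite{WY14,QZ24}.

\begin{lemma}[Qiu--Zhou]\label{lem:QZ}
A smooth solution in $B_R$ with $|Du|\leq L$ satisfies $|D^2u|\leq C(n,\Theta,R,L)$ in $B_{R/2}$.
\end{lemma}

\begin{proof}
If $n=2$, we add a flat variable. So we may assume that $n\geq3$ and that either the phase is critical or $u$ is convex. In both cases \eqref{eq:cone-facts} holds, and $|\kappa_i|\leq H$.

Let $X$ be the position vector of $M$, and let $G$ be the metric induced on $M$ by $(X,\nu)\colon M\to\R^{2n+2}$. In a principal frame $G_{ij}=(1+\kappa_i^2)\delta_{ij}$, and the volume density of $G$ relative to $M$ is $V=\prod(1+\kappa_i^2)^{1/2}$. By \cite[Section~3, in particular Theorem~3.1]{QZ24}, we have $\Delta_G=G^{ij}\nabla_{ij}$, and there are constants $J(n)$ and $\epsilon(n)>0$ such that $b=\log(H+J)$ satisfies
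\begin{equation}\label{eq:jacobi}
    \Delta_Gb\geq\epsilon|\nabla_Gb|^2-n.
\end{equation}
After adding a constant, $b\geq1$. With $\mathcal T:=\sum(1+\kappa_i^2)^{-1}$, the Codazzi equations and the differentiated SLCE give
\[
    \Delta_GX=\sum_i\frac{\kappa_i}{1+\kappa_i^2}\,\nu,\qquad
    \Delta_G\nu=-(n-\mathcal T)\nu.
\]
So $(X,\nu)$ has bounded mean curvature. As $\Delta_Gb\geq-nb$, the Michael--Simon mean value inequality \cite{MS73} bounds $\sup_{B_{R/2}}b$ by $C\int_{B_{3R/4}}bV$. Here and below, integrals are taken over the part of $M$ above the indicated ball.

Let $\varphi$ be either $1$ or $b$. Let $B\Subset B'\Subset B_R$ be balls, and let $\eta\in C_c^\infty(B')$ be a cutoff function equal to $1$ on $B$. Integration by parts gives
\[
    n\int\eta^2\varphi\nu_{n+1}V
    =\int\eta^2\varphi\nu_{n+1}\mathcal TV
    +\int G\bigl(\nabla_G(\eta^2\varphi),\nabla_G\nu_{n+1}\bigr)V.
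\]
We have $\nu_{n+1}\geq c(L)$, $|\nabla_G\nu_{n+1}|\leq1$ and $|\nabla_G\eta|^2\leq C\mathcal T$. Moreover,
\[
    \mathcal TV=\re\Bigl(e^{-\ii\Theta}\sum_i\prod_{j\neq i}(1+\ii\kappa_j)\Bigr)
    \leq n\sum_{k=0}^{n-1}\sigma_k.
\]
Young's inequality therefore yields
\begin{equation}\label{eq:int1}
    \int_B\varphi V\leq C\int_{B'}\Bigl(\varphi\sum_{k=0}^{n-1}\sigma_k+|\nabla_G\varphi|V\Bigr).
\end{equation}

For $1\leq k\leq n-1$, the Newton tensor $\sigma_k^{ij}$ is divergence free, and $\sigma_k^{ij}\nabla_{ij}X_{n+1}=k\sigma_k\nu_{n+1}$. Its eigenvalues $\partial\sigma_k/\partial\kappa_i$ are nonnegative by \eqref{eq:cone-facts}. They are bounded both by $C\sigma_{k-1}$ and by $CV(1+\kappa_i^2)^{-1/2}$. Testing with $\eta\varphi$ gives
\begin{equation}\label{eq:int2}
    \int_B\varphi\sigma_k\leq C\int_{B'}\bigl(\varphi\sigma_{k-1}+|\nabla_G\varphi|V\bigr).
\end{equation}
Applying \eqref{eq:int1} and \eqref{eq:int2} on intermediate balls, we obtain $\int_B\varphi V\leq C\int_{B'}(\varphi+|\nabla_G\varphi|V)$. For $\varphi=1$ this bounds $\int V$ locally. Testing \eqref{eq:jacobi} with $\eta^2V$ then bounds $\int|\nabla_Gb|^2V$ locally. Since $b\leq CV$, the choice $\varphi=b$ bounds $\int_{B_{3R/4}}bV$.
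\end{proof}

\subsection{Approximation by smooth solutions}

We first put the equation in homogeneous form. On $\partial\cC_\Theta$,
\[
    \frac d{d\lambda}\Big|_{\lambda=1}\cA(\lambda S)=\sum_i\frac{\kappa_i}{1+\kappa_i^2}>0;
\]
compare \cite[Section~3]{QZ24}. Indeed, if $\Theta\geq(n-1)\pi/2$, all $\kappa_i$ are positive. In the critical case the positive angles $\pi-2\arctan\kappa_i$ add up to $2\pi$, and the sum is the area of the $n$-gon inscribed in the unit circle with these central angles.

So a ray from the origin meets $\partial\cC_\Theta$ at most once, and does so transversally. On the open convex cone $\cK:=\{\lambda S:\lambda>0,\ S\in\partial\cC_\Theta\}$, define $f(\lambda S):=\lambda$. The function $f$ is smooth, orthogonally invariant and homogeneous of degree one, and $(f^{ij})>0$. It is concave, because $\{f\geq1\}=\cC_\Theta$ is convex. The SLCE is $f(S[u])=1$. With $k:=\tan(\Theta/n)$ we have $f(kI)=1$. Concavity and \eqref{eq:cone-facts} (or positivity of the $\kappa_i$, if $n=2$) give
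\begin{equation}\label{eq:H}
    H\geq nkf,\qquad|\kappa_i|\leq H\qquad\text{on }\cK.
\end{equation}

\begin{lemma}\label{lem:approximation}
Near each point of its domain, a viscosity solution $u$ is a uniform limit of smooth solutions.
\end{lemma}

The proof combines the usual penalization for obstacle problems (see \cite{Ger85}) with a maximum principle for the curvature of the type used in \cite{CNS88}. The obstacle pins the solution to $u$ on a sphere, leaves it free near the center, and makes it nearly radial at the outer boundary.

\begin{proof}
By Theorem~\ref{thm:lipschitz}, we may assume that $u$ has Lipschitz constant $L\geq1$ near the origin. For small $R$, let $q_0$ be the convex function whose graph is a spherical cap of curvature $k$ and which vanishes on $\partial B_R$. We may assume $|Dq_0|\leq1$. Set
\[
    q_t:=q_0+\frac{8Lt}R\bigl(|x|^2-R^2\bigr),\qquad0\leq t\leq1.
\]
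Then $D^2q_t=kP(Dq_0)+16LtR^{-1}I$ and $P(Dq_t)\leq P(Dq_0)+C(L)tI$. Fix $R$ so small that $S[q_t]\geq kI$ for all $t$. Each $q_t$ is then a subsolution. Add a constant to $u$ so that $u(0)=-2LR$. Then $u<q_1$ near $\partial B_R$, while $q_1\leq-6LR<u$ on $\overline B_{R/2}$.

Given $\eps>0$, choose $\chi\in C_c^\infty(B_R)$ with $\chi\geq(u-q_1)^+$, such that the obstacles $\phi_t:=q_t+\chi$ satisfy
\begin{equation}\label{eq:obstacle}
    \phi_1\leq u+\eps\ \text{ on }\partial B_{R/2},\qquad
    \phi_1\geq u+3\eps\ \text{ in }B_{R/4}.
\end{equation}
Let $\Lambda$ be smooth, convex, nondecreasing and unbounded on $\R$, with $\Lambda=0$ on $(-\infty,0]$. For $\delta>0$ put
\[
    \psi(x,x_{n+1}):=1+\Lambda\Bigl(\frac{x_{n+1}-\phi_t(x)}\delta\Bigr),
    \qquad\psi':=\partial_{n+1}\psi\geq0.
\]
We seek $v\in C^\infty(\overline B_R)$, with $S[v]\in\cK$ on $\overline B_R$, such that
\begin{equation}\label{eq:penalized}
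    f(S[v])=\psi(x,v)\ \text{ in }B_R,\qquad v=0\ \text{ on }\partial B_R.
\end{equation}
Such a $v$ is a subsolution of the SLCE, and it is a solution wherever $v\leq\phi_t$. The constants in Steps 1--3 do not depend on $t$ or $\delta$.

\smallskip
\emph{Step 1: height bounds.} Lemma~\ref{lem:comparison} on the set $\{v<q_t\}$ shows that $v\geq q_t$. At a positive maximum of $v-\phi_t$ we have $S[v]\leq S[\phi_t]\leq CI$, so $\psi\leq C/k$ at that point. Hence
\begin{equation}\label{eq:height}
    q_t\leq v\leq\phi_t+C_1\delta,\qquad1\leq\psi(x,v)\leq C_1.
\end{equation}

\smallskip
\emph{Step 2: interior maxima of $HW$.} We compute on the graph $M$ of $v$. Let $\Box:=f^{ij}\nabla_{ij}$ and $Q:=f^{ij}h_{il}h_{lj}$. The Simons identity and the Codazzi equations, together with the concavity and homogeneity of $f$, give
\[
    \Box H\geq\Delta_M\psi+\psi|h|^2-QH,\qquad
    \Box\nu_{n+1}=-Q\nu_{n+1}-\psi'+\nu_{n+1}\,D\psi\cdot\nu.
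\]
Here $D\psi$ is the gradient in $\R^{n+1}$. Since $\Lambda$ is convex,
\[
    \Delta_M\psi=\tr_{TM}D^2\psi+H\,D\psi\cdot\nu\geq-C_2\psi'+H\,D\psi\cdot\nu,
    \qquad C_2:=n\max_{t,x}|D^2\phi_t|.
\]
At an interior maximum of $HW=H/\nu_{n+1}$ we obtain
\[
    0\geq\Box H-HW\,\Box\nu_{n+1}\geq\psi|h|^2+\psi'(HW-C_2).
\]
As $\psi|h|^2>0$, this forces $HW<C_2$.

\smallskip
\emph{Step 3: the boundary.} Write $\cM(v):=\max_{\overline B_R}HW$, and fix
\[
    \cM_0>\max\bigl\{C_2,\ \max_t\cM(q_t)\bigr\}.
\]
By \eqref{eq:H} and \eqref{eq:height}, the solutions with $\cM(v)\leq\cM_0$ are bounded in $C^2(\overline B_R)$, and their matrices $S[v]$ stay in a compact subset of $\cK$. The linearization $\mathcal L$ of $v\mapsto f(S[v])$ at such a solution is thus uniformly elliptic, with bounded coefficients and no zeroth-order term.

We claim that, for small $\delta$, no solution of \eqref{eq:penalized} has $\cM(v)=\cM_0$. Otherwise there are such solutions $v_j$ with $\delta_j\to0$ and $t_j\to t$. Let $A=\{R'\leq|x|\leq R\}$ be an annulus on which $\chi=0$. By \eqref{eq:height} and the $C^2$ bound, $v_j\to q_t$ in $C^1(A)$. Let $Z=x_a\partial_b-x_b\partial_a$ be a rotation field. The obstacle is radial in $A$, so
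\[
    (\mathcal L_j-\psi'_j)Zv_j=0\ \text{ in }A,\qquad
    Zv_j=0\ \text{ on }\partial B_R,\qquad\sup_A|Zv_j|\to0.
\]
For a large fixed $\lambda$, the function $\omega:=e^{\lambda R^2}-e^{\lambda|x|^2}\geq0$ satisfies $(\mathcal L_j-\psi_j')\omega\leq0$ in $A$. Hence $|Zv_j|\leq o(1)\,\omega$, and $D(Zv_j)\to0=D(Zq_t)$ uniformly on $\partial B_R$. The rotation fields span the tangent spaces of $\partial B_R$. Therefore the tangential and mixed second derivatives of $v_j-q_t$ tend to zero uniformly on $\partial B_R$.

By Step 2, $\cM(v_j)$ is attained at a point $x_j\in\partial B_R$. Along a subsequence, $x_j\to x$ and
\[
    D^2v_j(x_j)\to D^2q_t(x)+c\,x\otimes x
\]
for some $c\in\R$. On $\partial B_R$ we have $\psi=1$, so $F(Dv_j,D^2v_j)=\Theta\leq F(Dq_t,D^2q_t)$ there. Strict ellipticity gives $c\leq0$. Thus $\cM_0\leq\cM(q_t)$, a contradiction.

\smallskip
\emph{Step 4: existence.} Fix $\delta$ so small that the claim holds and $C_1\delta\leq\eps$. Consider the set of $t\in[0,1]$ for which \eqref{eq:penalized} has a solution with $\cM(v)<\cM_0$. It contains $0$, with $v=q_0$. It is open by the implicit function theorem, since $\psi'\geq0$. It is closed by Step 3 and the global Evans--Krylov and Schauder estimates \cite[Chapter~17]{GT01}. So there is a solution $v$ for $t=1$.

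On the set $\{v<u\}\Subset B_R$ we have $v<\phi_1$, so $v$ solves the SLCE there. By Lemma~\ref{lem:comparison} this set is empty. By \eqref{eq:obstacle} and \eqref{eq:height}, $v\leq u+2\eps$ on $\partial B_{R/2}$, and Lemma~\ref{lem:comparison} extends this bound to $B_{R/2}$. Hence
\[
    u\leq v\leq u+2\eps<\phi_1\qquad\text{in }B_{R/4}.
\]
In particular $v$ is a smooth solution of the SLCE in $B_{R/4}$. The radius $R$ does not depend on $\eps$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (ii) implies (iii), and (iv) implies (v). If (i) fails, then (iii) fails by Theorem~\ref{thm:jump} and (v) fails by Theorem~\ref{thm:holder-failure}. It remains to derive (ii) and (iv) from (i), and we may assume $\Theta\geq0$.

If $\Theta=0$, then $n=2$ and the SLCE is the minimal surface equation. Its interior estimates, and the solvability of its Dirichlet problem in a disc with smooth data, are classical \cite[Chapter~16]{GT01}. They give (iv) and, with Lemma~\ref{lem:comparison}, also (ii).

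If $\Theta>0$, then (iv) is Lemma~\ref{lem:QZ}. Let $u$ be a viscosity solution, and let $v_j\to u$ be the smooth solutions given by Lemma~\ref{lem:approximation} on a small closed ball. They converge uniformly, so they are equicontinuous. On successively smaller balls, Theorem~\ref{thm:lipschitz} bounds $Dv_j$, Lemma~\ref{lem:QZ} bounds $D^2v_j$, and the Evans--Krylov theorem for $f(S[v_j])=1$ bounds a H\"older norm of $D^2v_j$. Thus $u$ is a classical solution with H\"older continuous Hessian, and it is analytic by \cite{Mor58}.
\end{proof}

\section{A H\"older estimate in the supercritical phases}\label{sec:holder}

For Theorem~\ref{thm:holder} we pass to a parallel hypersurface, which has bounded curvature and solves a concave equation. This plays the role of the rotation of the gradient graph in \cite{Yu06} and in the compactness argument of Li \cite{Li19}. We then bound the order to which a Legendre transform of $u$ can degenerate.

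\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Assume $\Theta>0$ and $u(0)=0$. All bounds below depend only on $n,\Theta,R,L$. It suffices to prove
\begin{equation}\label{eq:pointwise}
    |Du(x)-Du(0)|\leq C|x|^\alpha\qquad\text{for }|x|\leq c,
\end{equation}
since this can be applied in $B_{R/2}(x_0)$ for each $x_0\in B_{R/2}$.

The equation gives $\kappa_i>-\tau$, where $\tau:=\tan((n-1)\pi/2-\Theta)$. Fix $K\geq1+\tau(1+L^2)^{3/2}$ with $KR\geq16L$. Then $D^2u+KI\geq I$. For $\xi\in B_{2L}$, define
\[
    w(\xi):=\max_{|x|\leq R/4}\Bigl(\xi\cdot x-u(x)-\frac K2|x|^2\Bigr).
\]
The maximum is interior because $KR/4>3L$. So $w$ is smooth, and the maximum point $x=Dw(\xi)$ is characterized by $\xi=Du(x)+Kx$. In particular,
\begin{equation}\label{eq:w-bounds}
    0<D^2w\leq I,\qquad|\xi-KDw(\xi)|\leq L,\qquad
    Dw(\xi_0)=0\ \text{ for }\xi_0:=Du(0).
\end{equation}

\smallskip
\emph{Step 1: the derivatives of $w$ of each order are uniformly bounded, and every limit of such functions $w$ is analytic.} Fix $0<d<\min\{1/(2K),R/8\}$ with
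\[
    \widetilde\Theta:=\Theta-n\arctan d>\frac{(n-2)\pi}2.
\]
For $\tilde x\in B_{R/2}$, set
\[
    \tilde u(\tilde x):=\min_{|x-\tilde x|\leq d}
    \Bigl(u(x)-\sqrt{d^2-|x-\tilde x|^2}\Bigr).
\]
The function being minimized is uniformly convex in $x$, and its minimum point $x=\pi(\tilde x)$ is interior. So $\tilde u$ is smooth, and
\[
    \tilde x=x+\frac{d\,Du(x)}{\sqrt{1+|Du(x)|^2}},\qquad
    D\tilde u(\tilde x)=Du(x),\qquad
    \pi(\tilde x)=\tilde x-\frac{d\,D\tilde u}{\sqrt{1+|D\tilde u|^2}}.
\]
The first identity characterizes the minimum point. The graph of $\tilde u$ is part of the parallel hypersurface $X-d\nu$, whose principal curvatures are
\[
    \lambda_i=\frac{\kappa_i}{1+d\kappa_i}\in\Bigl(-2\tau,\frac1d\Bigr).
\]
Hence $\tilde u$ is bounded in $C^2$. Moreover,
\[
    \arctan\bigl((1+d^2)\lambda_i-d\bigr)
    =\arctan\frac{\kappa_i-d}{1+d\kappa_i}=\arctan\kappa_i-\arctan d.
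\]
So $\widetilde S:=(1+d^2)S[\tilde u]-dI$ satisfies $\cA(\widetilde S)=\widetilde\Theta$, and it lies in a fixed compact set $\mathcal E\subset\partial\cC_{\widetilde\Theta}$. By convexity of $\cC_{\widetilde\Theta}$,
\[
    \min_{S_0\in\mathcal E}\tr\bigl[(I+S_0^2)^{-1}(\widetilde S-S_0)\bigr]=0.
\]
This is a concave, uniformly elliptic equation for $\tilde u$. Its coefficients depend on $\tilde x$ through the Lipschitz function $D\tilde u$. The $C^{2,\alpha}$ estimate \cite[Theorems~6.6 and~8.1]{CC95}, followed by Schauder estimates for $\cA(\widetilde S)=\widetilde\Theta$, bounds the derivatives of $\tilde u$ of each order in $B_{7R/16}$. Limits of the functions $\tilde u$ solve the same analytic elliptic equation, so they are analytic.

Now define
\[
    \Psi:=D\tilde u+K\pi,\qquad
    Y(\xi):=Dw(\xi)+\frac{d\,p}{\sqrt{1+|p|^2}},\quad\text{where }p=\xi-KDw(\xi).
\]
Then $Y$ maps $B_{2L}$ into $B_{3R/8}$, and $\Psi\circ Y=\mathrm{id}$ and $Dw=\pi\circ Y$. By \eqref{eq:w-bounds}, $DY=(D\Psi\circ Y)^{-1}$ is uniformly bounded. Repeated differentiation bounds all derivatives of $Y$, and hence of $w$. The two identities pass to the limit, and the analytic inverse function theorem completes Step 1.

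\smallskip
\emph{Step 2: there are $N\geq2$ and $c>0$ such that}
\begin{equation}\label{eq:finite-type}
    \sum_{k=2}^N|\partial_e^kw(\xi_0)|\geq c\qquad\text{for every unit vector }e.
\end{equation}
Otherwise there are solutions $u_j$ and unit vectors $e_j$ for which the sum with $N=j$ is less than $1/j$. By Step 1, a subsequence yields a convex analytic function $w$ on $B_{2L}$, a point $\xi_0\in\overline B_L$ and a unit vector $e$, such that $Dw(\xi_0)=0$ and $\partial_e^kw(\xi_0)=0$ for all $k\geq2$. Then $w_{ee}=0$ on the whole chord of $B_{2L}$ through $\xi_0$ in the direction $e$. By convexity $D^2w\,e=0$ on this chord, so $Dw=0$ on it. The second bound in \eqref{eq:w-bounds} now confines the chord to $\overline B_L$, which is impossible.

\smallskip
\emph{Step 3: conclusion.} For a unit vector $e$, the function $g(s):=e\cdot Dw(\xi_0+se)$ is nondecreasing and $g(0)=0$. We combine \eqref{eq:finite-type} with Taylor's formula and the equivalence of norms on polynomials of degree at most $N-1$. For $0\leq s\leq\min\{1,L/2\}$ this gives
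\[
    g(s)=\max_{[0,s]}|g|\geq cs^{N-1}-Cs^N.
\]
Using this for small $s$ and monotonicity for larger $s$, we obtain
\[
    |Dw(\xi)|\geq c|\xi-\xi_0|^{N-1}\qquad\text{in }B_{2L}.
\]
If $|x|<L/K$, then $\xi=Du(x)+Kx$ lies in $B_{2L}$ and $Dw(\xi)=x$. Therefore
\[
    |Du(x)-Du(0)|\leq|\xi-\xi_0|+K|x|\leq C|x|^{1/(N-1)},
\]
which is \eqref{eq:pointwise}.
\end{proof}

\end{document}
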